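# The Levi problem and the union problem fail for Stein spaces of dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an open subset of a normal Stein threefold that is locally Stein and is an increasing union of Stein open sets, but is not Stein. This disproves a conjecture of Colţoiu and settles the Levi problem for Stein spaces in the last open dimension. It also answers the union problem for Stein spaces negatively. A second construction shows that the union problem fails, in every dimension at least three, on a normal Stein space with a single singular point.

## 1. Introduction

An open subset $D$ of a Stein space $X$ is *locally Stein* if every point of $X$ has a neighborhood $U$ such that $U\cap D$ is Stein. The following are the two basic questions about Stein open subsets of singular spaces; see [S2], [FN] and [C, Questions 1 and 2].

* **Levi problem.** Is every locally Stein open subset of a Stein space Stein?
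* **Union problem.** Is every increasing union of Stein open subsets of a Stein space Stein?

### Previous results

Both answers are affirmative in $\mathbb C^k$, by Oka [O] and Behnke–Stein [BS], and in Stein manifolds, by Docquier–Grauert [DG].

Andreotti and Narasimhan [AN] solved the Levi problem affirmatively for isolated singularities, and hence in dimension two. In dimension three, Colţoiu and Diederich [CD] solved it for complements of hypersurfaces, and Colţoiu conjectured an affirmative answer in general [C, Conjecture 1]. Recently Kusakabe and Ohsawa [KO], using the Cœuré–Loeb bundle and work of Preda [P], gave counterexamples in every dimension at least four. Dimension three remained open.

The union problem was open in every dimension at least two, even for isolated singularities [C, §3]. (An affirmative answer for isolated singularities was claimed in the earlier preprint [Al]; Theorem B refutes it.) Fornæss [F] showed that an abstract increasing union of Stein manifolds need not be Stein. Kusakabe and Ohsawa found a holomorphically separable example, but left open whether it is an open subset of a Stein space. Their counterexample to the Levi problem is not an increasing union of Stein open sets, because it contains a compact set lying in no Stein open subset.

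### New results

**Theorem A.** *There are a normal Stein space $X$ of dimension three, an open set $D\subset X_{\rm reg}$, a function $b\in\mathcal O(X)$ and a number $r>0$ such that:*

1. *$D$ is an increasing union of Stein open sets;*
2. *$D\cap\{|b|<r\}$ is Stein, and $D\cap\{|b|>\delta\}$ is Stein for every $\delta>0$; in particular, $D$ is locally Stein;*
3. *$D$ is not Stein.*

**Theorem B.** *For every $k\ge3$ there are a normal Stein space $X$ of dimension $k$ with exactly one singular point and an open set $D\subset X_{\rm reg}$ that is an increasing union of Stein open sets but is not Stein.*

In both theorems $D$ can be taken connected and relatively compact (§8). Theorem B shows that the theorem of Andreotti and Narasimhan has no analogue for increasing unions. Taking products with polydisks in Theorem A, and using [AN], gives:

**Corollary.** *The Levi problem has an affirmative answer for all Stein spaces of dimension $k$ if and only if $k\le2$.*

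The union problem in dimension two [C, Conjecture 2] is not decided here.

### The idea

The domain in Theorem A is an infinite ladder that spirals into a singular curve. It has two strands $\sigma=\pm1$, joined by a rung at each level $n$. On strand $\sigma$, a neck at level $n$ degenerates along $b=\sigma s_n$, where $s_n\to0$. The hull of a fixed compact set can close up at level $n$ by using both degenerations, but it must then overcome the mismatch $2s_n$ between them. The exponents are tuned so that, seen from the bottom of the ladder, this requires $b$ to vary by an amount bounded above and below independently of $n$. Hulls therefore escape over a large disk in $b$, but not over a small one.

The degenerating necks are inspired by Fornæss' example [F]. The cyclic gluing is modeled on Hirzebruch's cusps [Hi], which also underlie [KO], and on the Green functions of Hénon maps.

## 2. Tools

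We write psh for plurisubharmonic. We use the following known results.

**(T1)** (Narasimhan [N].) A complex space with a continuous exhaustion function that is strictly psh outside a compact set is holomorphically convex. It is Stein if the function is strictly psh everywhere. Recall that the Remmert reduction of a holomorphically convex normal space collapses each maximal compact connected analytic subset to a point and produces a normal Stein space.

**(T2)** Let $H$ be the holomorphic hull of a compact set $K$ in a Stein manifold. If $u$ is continuous and psh near $H$, then $\max_Hu=\max_Ku$. Indeed, $H$ has a basis of Runge Stein neighborhoods, and in these the holomorphic and psh hulls of $K$ both equal $H$ [Hö, §5.2].

**(T3)** (Grauert [G].) A compact connected curve with negative definite intersection matrix in a smooth surface can be contracted to a normal point.

**(T4)** (Knorr–Schneider [KS, §3].) Let $f:U\to\Delta$ be a holomorphic map from a complex space to a disk. Suppose that $f$ is 1-convex: there is a smooth function $\psi:U\to\mathbb R$, strictly psh on some set $\{\psi>c_0\}$, such that $f$ is proper on every set $\{\psi\le c\}$. Then every point of $\Delta$ has a neighborhood whose preimage is holomorphically convex.

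**(T5)** (Siu [S1].) A closed Stein subvariety of a complex space has a Stein open neighborhood.

The first lemma is the usual Runge argument; compare the proof of [KO, Proposition 1.4].

**Lemma 1.** *Let a holomorphically separable manifold $\Omega$ be an increasing union of Stein open sets $\Omega_n$. Suppose that for every compact $K\subset\Omega$ there is a compact $K^*\subset\Omega$ containing the hull of $K$ in $\Omega_n$ for all large $n$. Then $\Omega$ is Stein.*

*Proof.* Let $q\notin K^*$. Choose a compact exhaustion $K\cup\{q\}=K_1\subset K_2\subset\cdots$ and sufficiently large indices $n_1<n_2<\cdots$ with $K_i^*\subset\Omega_{n_i}$. Some $f_1\in\mathcal O(\Omega_{n_1})$ satisfies $|f_1(q)|>\max_K|f_1|$. Any $f_i\in\mathcal O(\Omega_{n_i})$ is holomorphic near the hull of $K_i$ in $\Omega_{n_{i+1}}$. By Oka–Weil, it can be approximated on $K_i$ by some $f_{i+1}\in\mathcal O(\Omega_{n_{i+1}})$. In the limit we obtain $f\in\mathcal O(\Omega)$ with $|f(q)|>\max_K|f|$. Thus $\Omega$ is holomorphically convex. ∎

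**Lemma 2.** *Let $K$ and $\mathcal K_n$ be compact subsets of a complex manifold $D$, with $\bigcup_n\mathcal K_n$ not relatively compact in $D$. Suppose that through each point of $\mathcal K_n\setminus K$ there passes a germ of complex curve contained in $\mathcal K_n$. Then $D$ is not Stein.*

*Proof.* A strictly psh function can attain its maximum over $\mathcal K_n$ only on $K$. So it is bounded above on $\bigcup_n\mathcal K_n$ and is not an exhaustion. ∎

The next lemma is a variant of Zariski's lemma on fibers.

**Lemma 3.** *Let $C$ be a compact connected curve in a normal surface $Y$, with $Y\setminus C$ smooth. Let $\hat Y\to Y$ be an infinite cyclic covering in which the preimage $\hat C$ of $C$ is connected and has compact irreducible components. Let $Z$ be an effective $\mathbb Q$-divisor with support $\hat C$. Suppose that near each component of $\hat C$, the divisor $Z$ is a multiple of the divisor of a holomorphic function, and that a generating deck transformation multiplies $Z$ by a number $d\ne1$.*

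*Then there is a continuous function $\varphi\ge0$ near $C$ that vanishes exactly on $C$ and is smooth and strictly psh off $C$.*

*Proof.* After resolving and blowing up, we may assume that $Y$ is smooth and that $C=\bigcup C_i$ has simple normal crossings. Each component $\hat C_k$ of $\hat C$ maps isomorphically to some $C_i$. Write $Z=\sum m_k\hat C_k$ with $m_k>0$. Since $Z\cdot\hat C_k=0$, we have $\hat C_k^2=-\sum m_l/m_k$, summed over the double points $\hat C_k\cap\hat C_l$ on $\hat C_k$.

Given real numbers $t_i$, put $\hat t_k=t_i$ when $\hat C_k$ lies over $C_i$. Then
$$\Big(\sum t_iC_i\Big)^2=-\sum m_km_l\Big(\frac{\hat t_k}{m_k}-\frac{\hat t_l}{m_l}\Big)^2,$$
where the sum runs over one lift of each double point of $C$. The terms do not depend on the lifts. If the sum vanishes, then $\hat t_k/m_k$ is independent of $k$, and hence is zero because $d\ne1$. So $C$ is negative definite. Contract it by (T3), and let $\varphi$ be the squared norm in a local embedding centered at the resulting point. ∎

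The last lemma is standard in deformation theory; compare [R].

**Lemma 4.** *Let $Y,C,\varphi$ be as in Lemma 3, with $Y$ a closed subvariety of a complex space $\mathcal X$ that is smooth along $Y\setminus C$. Let $h\ge0$ be a continuous function near $C$ with zero set $Y$. Suppose that near each point of $Y\setminus C$ we have $h=\eta\sum|b_i|^2$, where $\eta>0$ is smooth and the $b_i$ are part of a coordinate system.*

*Then there are an arbitrarily small open neighborhood $N\Subset\mathcal X$ of $C$, a continuous function $\psi$ on $\overline N$, and $\delta>0$ such that $\psi=0$ on $C$, $\psi$ is smooth and strictly psh on $N\cap\{\psi>1\}$, and*
$$\partial N\cap\{\psi\le2,\ h\le\delta\}=\emptyset.$$

*Proof.* Shrink the domain of $\varphi$ and multiply $\varphi$ by a large constant, so that $Q=\{\varphi\le3\}$ is compact. Extend $\varphi$ to a continuous function $\tilde\varphi$ near $Q$ in $\mathcal X$ that is smooth near $Q'=\{1\le\varphi\le3\}$. Along $Q'$, the Levi form of $h$ is semipositive with kernel $TY$. So for large $T$, the function $\psi=\tilde\varphi+Th$ is strictly psh on a neighborhood $O$ of $Q'$.

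Choose $N$ with $Q\subset N\Subset O\cup\{\psi<1\}$. On $\partial N\cap Y$ we have $\psi>3$. Hence $h$ is positive on the compact set $\partial N\cap\{\psi\le2\}$. ∎

## 3. The threefold and the domain

Put $M=e^{307}$ and let $\varepsilon>0$ be sufficiently small. Only finitely many smallness conditions will be imposed on $\varepsilon$. The letter $\sigma$ denotes a sign $\pm1$.

### 3.1. The pieces

Each piece has a coordinate $b$ and a continuous function $\varrho$. **In every piece we impose $|b|<M$ and $\varrho<\varepsilon$.** Fix a continuous nondecreasing function $\vartheta$ that equals $1$ on $[0,\frac1{10}]$ and $2$ on $[10,\infty)$.

* **$B$** has coordinates $(p_+,p_-,b)$. Put $z=p_+p_-$ and $W=1+p_++p_-$. We require $\frac1{20}<|W|<20$ and set $\varrho=|z|$.
* **$S^\sigma$** is the hypersurface
$$xV=z^4(b-\sigma z^2),\qquad |x|,|V|<\tfrac1{10},$$
in the space with coordinates $(x,V,z,b)$. We set $\varrho=|z|$.
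* **$A^\sigma$** consists of triples $(\xi,z,b)$ modulo $(\xi,z,b)\sim(-\xi,-z,b)$. Put $V=\xi^2-1$. We require $\frac1{20}<|V|<20$ and set $\varrho=|z|^{\vartheta(|V|)}$.
* **$P^\sigma$** has coordinates $(v,W,b)$ with $|v|,|W|<\frac1{10}$. We set $\varrho=|vW^2|$, and write $V=1/v$ where $v\neq0$.

All pieces are normal threefolds. Inside $B$ define
$$R=\{|W-1|<\tfrac12\},\qquad B^\sigma=\{|W-1|>\tfrac14,\ |p_\sigma|>|p_{-\sigma}|\},\qquad \Gamma=\{|p_+|=|p_-|\}.$$
Then $B=R\cup B^+\cup B^-$ and $\Gamma\subset R$. The set $R$ is the rung. On $B^\sigma$, the functions $(W,z,b)$ are coordinates, and
$$|p_\sigma|>\tfrac15,\qquad |p_\sigma-(W-1)|=|p_{-\sigma}|\le5|z|. \tag{1}$$

### 3.2. The gluing

Take copies $B_j,S_j^\sigma,A_j^\sigma,P_j^\sigma$ for $j\in\mathbb Z$, and make the following identifications. All of them preserve $b$, and roots are principal branches.

* Identify $B_j^\sigma\cap\{|W|>10\}$ with $S_j^\sigma\cap\{|x|>\frac1{20}\}$ by $x=1/W$, keeping $z$.
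* Identify $S_j^\sigma\cap\{|V|>\frac1{20}\}$ with $A_j^\sigma\cap\{|V|<\frac1{10}\}$ by $\xi=(1+V)^{1/2}$, keeping $z$.
* Identify $A_j^\sigma\cap\{|V|>10\}$ with $P_j^\sigma\cap\{|v|>\frac1{20}\}$ by $v=\zeta^{-2}$ and $W=z\zeta$, where $\zeta=\xi(1-\xi^{-2})^{1/2}$. Here $\zeta^2=V$ and $vW^2=z^2$.
* Identify $P_j^\sigma\cap\{|W|>\frac1{20}\}$ with $B_{j+1}^\sigma\cap\{|W|<\frac1{10}\}$ by $z=vW^2$, keeping $W$.

These maps are biholomorphic, preserve $\varrho$, and have closed graphs. For small $\varepsilon$, the gluing regions in each piece are disjoint. We obtain a normal Hausdorff threefold $\hat{\mathcal X}$. Let $\mathcal X$ be its quotient by the shift $j\mapsto j+1$.

The pieces still cover $\mathcal X$ if the bounds $\frac1{20},\frac1{10},20$ in §3.1 are replaced by the non-strict bounds $\frac1{15},\frac1{15},15$. Hence
$$(\varrho,b):\mathcal X\to[0,\varepsilon)\times\{|b|<M\}\quad\text{is proper.} \tag{2}$$
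Let $E=\{\varrho=0\}\subset\mathcal X$, and let $\hat E$ be its preimage in $\hat{\mathcal X}$. Off $E$, the space $\mathcal X$ is smooth and $b$ is a submersion. Each $E_\beta=E\cap\{b=\beta\}$ is a connected union of four compact rational curves.

Define the *levels* and *strands* by
$$L_j=B_j\cup\bigcup_\sigma(S_j^\sigma\cup A_j^\sigma\cup P_j^\sigma),\qquad T^\sigma=\bigcup_j(B_j^\sigma\cup S_j^\sigma\cup A_j^\sigma\cup P_j^\sigma),$$
and put $L_{\le n}=\bigcup_{j\le n}L_j$. The two strands are disjoint. Together with the rungs $R_j$ they cover $\hat{\mathcal X}$.

On $L_j$ let $s_j$ be the holomorphic function equal to $z^2$ on $B_j,S_j^\sigma,A_j^\sigma$ and to $vW^2$ on $P_j^\sigma$. Then
$$|s_j|\le\varrho\le|s_j|^{1/2}\ \text{ on }L_j,\qquad s_{j+1}=s_j^2\ \text{ on }L_j\cap L_{j+1}. \tag{3}$$
So $s_n$ extends holomorphically to $L_{\le n}$, and
$$y=-2^{-j}\log|s_j|$$
is a well-defined function $\hat{\mathcal X}\to(0,\infty]$. It is pluriharmonic off $\hat E$, and the shift divides it by $2$.

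### 3.3. The contraction

**Lemma 5.** *Every compact irreducible analytic subset of $\mathcal X$ of positive dimension lies in some $E_\beta$.*

*Proof.* Such a set lies in a fiber of $b$. It is a curve, because $\varrho$ has no local maximum on a fiber. Suppose that it is not contained in $E$, and let $C$ be its normalization.

On the induced cyclic covering of $C$, both $y$ and $\log y$ are superharmonic. The current $d^c\log y$ descends to $C$. Thus $dd^c\log y$ is a nonpositive exact current on $C$, and so it vanishes. Since $\log y$ is harmonic and $y$ is superharmonic, $y$ is finite and locally constant. The curve therefore lifts to a compact curve in $\hat{\mathcal X}\setminus\hat E$ along which $b$ and the $s_j$ are locally constant.

Now follow such a curve through the pieces. In $B_j$ it contains a set $\{p_+p_-=\text{const},\ b=\text{const}\}$, which is smooth and connected and meets both $S_j^+$ and $S_j^-$. At least one of the numbers $b-\sigma s_j$ is nonzero. For that $\sigma$, the curve continues through $S_j^\sigma$ as an annulus and enters $A_j^\sigma$. A curve meeting $A_j^\sigma$ or $P_j^\sigma$ continues to $B_{j+1}$. A curve meeting $S_j^\sigma$ meets $B_j$ or $A_j^\sigma$. So the curve meets infinitely many levels, contradicting compactness. ∎

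**Proposition 6.** *Collapsing each $E_\beta$ to a point turns $\mathcal X$ into a normal complex space $\mathcal X'$. The image $\Sigma$ of $E$ is a closed Stein curve, $\mathcal X'\setminus\Sigma\cong\mathcal X\setminus E$, and $b$ is holomorphic on $\mathcal X'$.*

*Proof.* By (2), the quotient map is proper and the quotient is Hausdorff. Give it the direct image structure sheaf. It suffices to show that this is a normal complex space near the image of each $E_\beta$.

The fiber $Y=\{b=\beta\}$ has only quotient singularities and isolated hypersurface singularities, all on $E_\beta$. So it is normal. Lemma 3 applies with $C=E_\beta$ and with $Z=2^{-n}\operatorname{div}(s_n)$ on $L_{\le n}$. Apply Lemma 4 with $h=|b-\beta|^2$, and put
$$U=N\cap\{\psi<2,\ |b-\beta|^2<\delta\}.$$
After decreasing $\delta$, the set $U$ contains $E_{\beta'}$ whenever $|\beta'-\beta|^2<\delta$.

Choose a smooth convex function $\chi$ on $(-\infty,2)$ that vanishes on $(-\infty,\frac32]$, is strictly increasing afterwards, and tends to infinity at $2$. The function $\chi(\psi)$ shows that $b:U\to\{|b-\beta|^2<\delta\}$ is 1-convex. By (T4), after shrinking the base, $U$ is holomorphically convex. By Lemma 5, its Remmert reduction collapses exactly the curves $E_{\beta'}$. This gives the required local structure.

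Finally, $b$ maps the analytic curve $\Sigma$ homeomorphically onto a disk. So $\Sigma$ has no compact component and is Stein. ∎

By (T5), choose a Stein open neighborhood $X$ of $\Sigma$ in $\mathcal X'$. By (2):

$$\text{for each }M'<M\text{ there is }\eta>0\text{ such that }\{\varrho\le\eta,\ |b|\le M'\}\text{ is a compact subset of }X. \tag{4}$$

The set $\{1<y<2\}\subset\hat{\mathcal X}$ is disjoint from its shifts, so we identify it with an open subset of $\mathcal X\setminus E$. Define
$$D=X\cap\{1<y<2\}\subset X_{\rm reg}.$$

### 3.4. Proof of Theorem A(1)

Put
$$D_n=D\cap\Big(L_{\le n-1}\cup B_n\cup\bigcup_\sigma\big(S_n^\sigma\cap\{|V|<\tfrac1{20}\}\big)\Big).$$
These open sets increase to $D$. Let $\chi_n=\max(|V|,\frac1{40})$ on $S_n^\pm$ and $\chi_n=\frac1{40}$ on the rest of $D_n$. This function is continuous and psh, because $|V|<\frac1{40}$ on $S_n^\pm\cap B_n$.

Let $\phi\ge0$ be a continuous strictly psh exhaustion of $X$. The function
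$$\phi+\frac1{y-1}+\frac1{2-y}+\frac1{\frac1{20}-\chi_n} \tag{5}$$
is strictly psh on $D_n$. A sequence on which it is bounded has a subsequence converging in $X$. By (3), $\varrho\ge\exp(-2^{n+1})$ on $D_n$, so the limit is not in $\Sigma$. The last three terms of (5) then force the limit to lie in $D_n$. Thus (5) is an exhaustion, and $D_n$ is Stein by (T1). ∎

## 4. Two families of weights

In this section we work on $\{1<y<2\}\subset\hat{\mathcal X}$. By (3), this set meets $L_j$ only if $2^{j+1}>\log(1/\varepsilon)$. So by taking $\varepsilon$ small, we may assume that all levels $j$ that occur are large. The symbols $o(\cdot)$ and $O(\cdot)$ refer to $j\to\infty$, uniformly in the point and in $n\ge j$.

On $B_j^\sigma\cup R_j$ put $\mu_\sigma=\log|8p_\sigma W|$ and
$$\lambda_\sigma=\begin{cases}\max(\mu_\sigma,0),&|W|\le\frac12,\\ \mu_\sigma,&\frac12\le|W|\le2,\\ \max(\mu_\sigma,3\log|W|),&|W|\ge2.\end{cases}$$
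By (1), $\mu_\sigma>0$ on $|W|=\frac12$ and $\mu_\sigma>3\log|W|$ on $|W|=2$. Hence $\lambda_\sigma$ is locally the maximum of at most two pluriharmonic functions. It is bounded above by an absolute constant. Again by (1),
$$\lambda_\sigma=0\ \text{ for }|W|\le\tfrac1{10},\qquad\lambda_\sigma=3\log|W|\ \text{ for }|W|\ge10. \tag{6}$$

Let $a\in\{32,-32\}$, and put
$$c_j=2^j-3a>0,\qquad t_j=4^j-9a\,2^j.$$
Fix $n$. For $j\le n$ define
$$f_n^\sigma=(c_j-3a)\log|W|+a\lambda_\sigma+t_jy+\sum_{i=j}^nc_i\log|b-\sigma s_i|\quad\text{on }B_j^\sigma\cup R_j, \tag{7}$$
$$f_n^\sigma=c_j\log|V/s_j^2|+t_jy+\sum_{i=j+1}^nc_i\log|b-\sigma s_i|\quad\text{on }S_j^\sigma\cup A_j^\sigma\cup P_j^\sigma. \tag{8}$$

These formulas agree on overlaps. On $B_j\cap S_j^\sigma$ this follows from (6) and $V/s_j^2=(b-\sigma s_j)W$. On $P_j^\sigma\cap B_{j+1}$, for $j<n$, it follows from (6) and the identities
$$V/s_j^2=W^2/s_j^3,\qquad 2c_j=c_{j+1}-3a,\qquad t_j+3\cdot2^jc_j=t_{j+1}.$$
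Set
$$u_n^\sigma=2^{-n}f_n^\sigma+\tfrac{51}8\,a\,y.$$
This is a continuous function with values in $[-\infty,\infty)$. It is defined on $T^\sigma\cap L_{\le n}$ and on the rungs $R_j$ with $j\le n$. For $a=32$ it is psh.

**Lemma 7.**

* **(a)** *On $R_j\cap B_j^\sigma$, for $j\le n$, we have*
$$u_n^{-\sigma}\le\max(0,u_n^\sigma)\ \text{ if }a=32,\qquad u_n^{\sigma}\le\max(0,u_n^{-\sigma})\ \text{ if }a=-32.$$
* **(b)** *If $a=32$, then $\max(u_n^+,u_n^-)\ge3+\frac12\log^+|b/s_n|$ on $\Gamma_n$.*
* **(c)** *If $a=32$, $r>0$, and $K$ is a compact set on which $|b|\le r$, then $\limsup_{n\to\infty}\sup_Ku_n^\sigma\le2\log r+408$. The supremum is over the points where $u_n^\sigma$ is defined.*
* **(d)** *If $a=-32$, then a point with $y=\frac32$ and $u_n^\sigma\le0$ satisfies $|b|\le2e^{306}$ and does not lie in $A_n^\sigma\cup P_n^\sigma$.*

*Proof.* On the top rung $R_n$, put $\tau=b/s_n$. Since $t_n-2^nc_n=-6a\,2^n$ and $\big|\log|W|\big|\le\log2$, formula (7) gives
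$$u_n^\sigma=2^{-n}c_n\log|\tau-\sigma|+\tfrac38ay+2^{-n}a\log|p_\sigma|+\theta,\qquad|\theta|\le1. \tag{9}$$
On $B_j$ we also have
$$\log|p_+|+\log|p_-|=-2^{j-1}y. \tag{10}$$

**(a)** We distinguish three cases.

*Case 1: $|b|\ge3|s_j|$.* For $i\ge j$ we have $|s_i/b|\le\frac134^{j-i}$. Hence
$$\Big|\log\Big|\frac{b-s_i}{b+s_i}\Big|\Big|\le3|s_i/b|\le4^{j-i}.$$
As $c_i\le2^{i+1}$, the sums in (7) for the two signs differ by at most $4\cdot2^j$. By (1) and (10),
$$\lambda_\sigma-\lambda_{-\sigma}=\log|p_\sigma/p_{-\sigma}|\ge2^{j-1}-\log25\ge2^{j-2}.$$
Since $|a|\,2^{j-2}=8\cdot2^j$, the difference $u_n^\sigma-u_n^{-\sigma}$ has the sign of $a$.

*Case 2: $|b|\le3|s_j|$ and $j<n$.* All terms of the sum in (7) are negative, and the last is at most
$$c_n\log(4|s_j|)=-(1+o(1))\,2^{n+j}y.$$
The terms outside the sum contribute $t_jy+O(2^j)\le(\frac12+o(1))\,2^{n+j}y$. Therefore
$$u_n^\pm\le-(\tfrac12+o(1))\,2^jy+408<0.$$

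*Case 3: $j=n$ and $|\tau|\le3$.* The first term of (9) is at most $2$ for either sign. By (1) and (10),
$$2^{-n}\log|p_\sigma|=o(1),\qquad2^{-n}\log|p_{-\sigma}|=-y/2+o(1).$$
For $a=32$ this gives $u_n^{-\sigma}\le3+12y-16y+o(1)<0$. For $a=-32$ it gives $u_n^\sigma\le3-12y+o(1)<0$.

**(b)** On $\Gamma_n$ we have $2^{-n}\log|p_\pm|=-y/4$. Also $\max_\sigma|\tau-\sigma|\ge\max(1,|\tau|)$. So (9) gives
$$\max(u_n^+,u_n^-)\ge\tfrac12\log^+|\tau|+12y-8y-1.$$

**(c)** Choose $l$ with $K\subset L_{\le l}$. For $n>l$ we have, on $K$,
$$f_n^\sigma=f_l^\sigma+\sum_{i=l+1}^nc_i\log|b-\sigma s_i|\le C_K+\sum_{i=l+1}^nc_i\log\big(r+e^{-2^i}\big).$$
After division by $2^n$, the right side tends to $2\log r$. Finally, $\frac{51}8ay\le408$.

**(d)** Here $\frac{51}8ay=-306$ and $t_jy\ge4^j$. Suppose that $|b|\ge2$, so that $|b-\sigma s_i|\ge|b|/2\ge1$. In (7), the first two terms are at least $-O(2^j)$. In (8), we have $|V/s_j^2|\ge|b-\sigma s_j|$: on $S_j^\sigma$ because $|x|<1$, and elsewhere because $|V|>\frac1{20}$ and $\varepsilon$ is small. In both cases
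$$f_n^\sigma\ge\sum_{i=j}^nc_i\log|b-\sigma s_i|\ge2^n\log(|b|/2).$$
This gives the bound on $b$. On $A_n^\sigma\cup P_n^\sigma$, formula (8) gives $f_n^\sigma\ge4^n$ for every $b$, so $u_n^\sigma\ge2^n-306>0$. ∎

## 5. The domain is locally Stein

We prove Theorem A(2) with $r=e^{-204}$. Take $a=32$, and define on $D\cap L_{\le n}$
$$\Psi_n=\begin{cases}\max(0,u_n^\sigma)&\text{on }T^\sigma,\\ \max(0,u_n^+,u_n^-)&\text{on the rungs.}\end{cases}$$
By Lemma 7(a), $\Psi_n$ is well defined, continuous and psh.

Let $\Omega$ be either $D\cap\{|b|<r\}$ or $D\cap\{|b|>\delta\}$. The sets $\Omega_n=\Omega\cap D_n$ are Stein and increase to $\Omega$. Let $K\subset\Omega$ be compact. For all large $n$,
$$\Psi_n>\max_K\Psi_n\quad\text{on }\Omega\cap\Gamma_n. \tag{11}$$
For the first choice of $\Omega$, Lemma 7(b) and (c) show that $\Psi_n\ge3$ on $\Omega\cap\Gamma_n$, while $\max_K\Psi_n\to0$. For the second choice, they show that $\Psi_n\ge\frac12(2^n+\log\delta)$ on $\Omega\cap\Gamma_n$, while $\max_K\Psi_n$ stays bounded.

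Choose $m$ such that $K\subset L_{\le m-2}$ and (11) holds for all $n\ge m$. Let $N\ge m$, and let $H$ be the hull of $K$ in $\Omega_N$.

**Claim.** *If $n\ge m$ and $H\subset L_{\le n}$, then $H\subset L_{\le n-1}$.*

*Proof.* The function $\Psi_n$ is psh near $H$. By (T2) and (11), $H$ does not meet $\Gamma_n$.

Define a holomorphic function $x_n$ on $D\cap(P_{n-1}^+\cup P_{n-1}^-\cup L_n)$ by
$$x_n=\begin{cases}1/W&\text{on }P_{n-1}^\pm\cup B_n,\\ x&\text{on }S_n^\sigma,\\ s_n^2(b-\sigma s_n)/V&\text{on }A_n^\sigma\cup P_n^\sigma.\end{cases}$$
We have $|x_n|<\frac1{10}$ on $S_n^\sigma\cup A_n^\sigma\cup P_n^\sigma$. So $x_n=1$ only at points of $B_n$ with $p_+=-p_-$, and these lie in $\Gamma_n$. On $P_{n-1}^\sigma\cap A_{n-1}^\sigma$ we have $|W|^2<20\varepsilon$, so $|1-x_n|>20$ there. Consequently
$$g=\max\big(\tfrac1{20},\,|1-x_n|^{-1}\big)$$
extends, by the constant $\frac1{20}$, to a continuous psh function on $(D\cap L_{\le n})\setminus\Gamma_n$.

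This set is a neighborhood of $H$, and $g=\frac1{20}$ on $K$. By (T2), $g=\frac1{20}$ on $H$. Every point of $H\cap L_n$ therefore satisfies $|x_n|\ge19$. Such a point lies in $B_n\cap\{|W|<\frac1{10}\}\subset L_{n-1}$. ∎

Since $H\subset L_{\le N}$, descending induction gives $H\subset\Omega\cap L_{\le m-1}\subset\Omega_m$. Applying (T2) to $|f|$ for $f\in\mathcal O(\Omega_m)$ shows that $H$ lies in the hull of $K$ in $\Omega_m$. That hull is compact and independent of $N$. By Lemma 1, $\Omega$ is Stein. ∎

## 6. The domain is not Stein

We prove Theorem A(3). Take $a=-32$ and $M'=2e^{306}<M$. By (3) and (4), we can fix $m$ so large that every point of $\bigcup_{j\ge m}L_j$ with $y=\frac32$ and $|b|\le M'$ satisfies $\varrho\le\eta$, and hence belongs to $D$. Put
$$K=B_m\cap\{|W|=\tfrac1{10},\ y=\tfrac32,\ |b|\le M'\}.$$
This is a compact subset of $D$.

For $n>m$, let $\mathcal K_n$ be the set of points of $L_{\le n}\setminus L_{\le m-1}$ with $y=\frac32$ that satisfy
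$$u_n^\sigma\le0\ \text{ on }T^\sigma,\qquad\min(u_n^+,u_n^-)\le0\ \text{ on the rungs.}$$
By Lemma 7(a), these conditions agree on overlaps. So $\mathcal K_n$ is closed in $L_{\le n}$. By Lemma 7(d), it misses $A_n^\pm\cup P_n^\pm$ and satisfies $|b|\le M'$. It is therefore closed in $\hat{\mathcal X}$, and by (2) it is a compact subset of $D$.

The set $\mathcal K_n$ contains the points of $S_n^\sigma$ with $x=V=0$ and $y=\frac32$, since $u_n^\sigma=-\infty$ there. At these points $\varrho\to0$ as $n\to\infty$. So $\bigcup_n\mathcal K_n$ is not relatively compact in $D$.

Let $q\in\mathcal K_n\setminus K$. Then $q$ is not on the boundary of $L_{\le m-1}$. Choose $\sigma$ with $u_n^\sigma(q)\le0$, and let $F$ be the germ at $q$ of the smooth surface $\{s_n=s_n(q)\}$. Near $q$,
$$F\cap\{u_n^\sigma\le0\}\subset\mathcal K_n.$$
If $u_n^\sigma(q)<0$, this set contains the whole germ $F$.

If $u_n^\sigma(q)=0$, all logarithms in (7) or (8) are finite at $q$. Since $a<0$, the function $u_n^\sigma$ is then, near $q$, the minimum of at most two pluriharmonic functions. Thus $u_n^\sigma\le\operatorname{Re}g$ for a holomorphic germ $g$ with $g(q)=0$, and $F\cap\{g=0\}\subset\mathcal K_n$.

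In both cases $\mathcal K_n$ contains a germ of complex curve through $q$. By Lemma 2, $D$ is not Stein. This completes the proof of Theorem A. ∎

## 7. An isolated singularity: proof of Theorem B

For the union problem one strand suffices. We twist the coordinate $b$ so that only one compact curve has to be contracted.

### 7.1. Construction

Now let $b=(b_1,\dots,b_{k-2})\in\mathbb C^{k-2}$. Let $\vartheta$ be as before, but equal to $8$ on $[10,\infty)$. We use three pieces.

* **$S$** is the smooth hypersurface $xV=b_1-z^2$ with $|x|<20$ and $|V|<\frac1{10}$. We set $\varrho=|z|$.
* **$A$** consists of triples $(\xi,z,b)$ modulo $(\xi,z,b)\sim(\omega^{-1}\xi,\omega z,\omega b)$ for $\omega^8=1$. Put $V=\xi^8-1$. We require $\frac1{20}<|V|<20$ and set $\varrho=|z|^{\vartheta(|V|)}$.
* **$P$** has coordinates $(v,W,b')$ with $|v|,|W|<\frac1{10}$. We set $\varrho=|vW^8|$.

Take copies indexed by $j\in\mathbb Z$ and glue as follows.

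* Identify $S_j\cap\{|V|>\frac1{20}\}$ with $A_j\cap\{|V|<\frac1{10}\}$ by $\xi=(1+V)^{1/8}$, keeping $z$ and $b$.
* Identify $A_j\cap\{|V|>10\}$ with $P_j\cap\{|v|>\frac1{20}\}$ by $(v,W,b')=(\zeta^{-8},\zeta z,\zeta b)$, where $\zeta=\xi(1-\xi^{-8})^{1/8}$.
* Identify $P_j\cap\{|W|>\frac1{20}\}$ with $S_{j+1}\cap\{|x|>10\}$ by $(x,z,b)=(1/W,\ vW^8,\ Wb'/64)$.

In each piece we impose $\varrho<\varepsilon$ and $\varrho'<\varepsilon$. Here $\varrho'=|b|$ on $S$ and $A$, and $\varrho'=\kappa(v,W)|b'|$ on $P$. The function $\kappa$ is continuous and bounded between positive constants. It equals $|v|^{1/8}$ where $|v|>\frac1{20}$, and $|W|/64$ where $|W|>\frac1{20}$.

The gluings preserve $\varrho$ and $\varrho'$. As in §3.2, we obtain a normal space $\hat{\mathcal X}$ of dimension $k$ and its quotient $\mathcal X$ by the shift. The map $(\varrho,\varrho'):\mathcal X\to[0,\varepsilon)^2$ is proper.

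Let $Y=\{\varrho'=0\}$ and $C=Y\cap\{\varrho=0\}$. The curve $C$ consists of two copies of $\mathbb P^1$, with coordinates $V$ and $W$, meeting at two points. The only singular point of $\mathcal X$ is the origin of $A$, which lies on $C$. The surface $Y$ is normal and is smooth off $C$.

On $L_j=S_j\cup A_j\cup P_j$, let $s_j$ equal $z^8$ on $S_j\cup A_j$ and $vW^8$ on $P_j$. Then $s_{j+1}=s_j^8$ on overlaps. So $y=-8^{-j}\log|s_j|$ is well defined, and the shift divides it by $8$. Lemma 3 applies to $(Y,C)$ with $Z=8^{-j}\operatorname{div}(s_j)$ and gives a function $\varphi$.

### 7.2. Contracting $C$

The eighth powers of the components of $b$ and $b'$ define sections $\beta_1,\dots,\beta_{k-2}$ of a line bundle $\mathcal L$ on $\mathcal X$. Its transition functions are $V$ and $(W/64)^8$, so its degrees on the two components of $C$ are $-1$ and $-8$.

Hence $\mathcal L|_C$ is negative, and $\mathcal L$ has a metric of negative curvature near $C$. To obtain one, extend a negatively curved metric from $C$ and multiply it by $\exp(T\sum_\alpha\theta_\alpha^2|g_\alpha|^2)$. Here the tuples $g_\alpha$ locally generate the ideal of $C$, the $\theta_\alpha$ form a partition of unity, and $T$ is large.

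Put $h=\sum_i\|\beta_i\|^{1/4}$. Locally, $h$ is $e^\gamma|b|^2$ or $e^\gamma|b'|^2$ with $\gamma$ strictly psh. Thus $h$ vanishes exactly on $Y$ and is strictly psh off $Y$. Apply Lemma 4 and set
$$\Phi=\max(\psi/2,\ h/\delta),\qquad U=N\cap\{\Phi<1\}.$$
The function $1/(1-\Phi)$ exhausts $U$ and is strictly psh on $\{\Phi>\frac12\}$. By (T1), $U$ is holomorphically convex.

By the maximum principle for $h$, every compact connected analytic subset of $U$ of positive dimension lies in $Y$. By the maximum principle for $\varphi$, it lies in $C$. So the Remmert reduction $X$ of $U$ contracts exactly $C$, to a point $o$. The space $X$ is normal and Stein, and it is smooth off $o$.

Put $D=X\cap\{1<y<2\}$. It is the increasing union of the sets
$$D_n=D\cap\big(L_{\le n-1}\cup(S_n\cap\{|V|<\tfrac1{20}\})\big).$$
On $D_n$ the function $\varrho$ is bounded away from zero, and $|V|<\frac1{40}$ on $S_n\cap P_{n-1}$. So the function (5) is again a strictly psh exhaustion, and $D_n$ is Stein.

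### 7.3. $D$ is not Stein

We work in the subset where $y=\frac32$ and all components of $b$ and $b'$ except the first vanish. We write $b,b'$ for those first components, and consider only large $j$. Define
$$\mathcal A_j=S_j\cap\{|b|\le|z||x|^2\},$$
$$\mathcal B_j=\big(A_j\cap\{|b|\le64|z|^5|V|^{-1/2}\}\big)\cup\big(P_j\cap\{|b'|\le64|s_j||W|^{-3}\}\big),$$
$$\mathcal C_j=S_j\cap\{|V|\le|z|,\ |x|<2\}.$$
These sets fit together as follows.

**(i)** The gluing formulas show that the two descriptions of $\mathcal B_j$ agree on $A_j\cap P_j$. They also show that $\mathcal B_j=\mathcal A_{j+1}$ on $P_j\cap S_{j+1}$.

**(ii)** On $S_j\cap A_j$, the inequality defining $\mathcal A_j$ is
$$|b|\le|z|\,|b-z^2|^2\,|V|^{-2}.$$
On $\mathcal A_j$ we have $|b|\le400|z|$, so this inequality gives $b=O(|z|^3)$. The same bound holds on $\mathcal B_j$. At points of either set, the right side is therefore $(1+o(1))|z|^5|V|^{-2}$. Now $|V|^{-2}>64|V|^{-1/2}$ exactly when $|V|<\frac1{16}$. Hence, on this overlap,
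$$\mathcal B_j\subset\mathcal A_j\ \text{ where }|V|<\tfrac1{17},\qquad\mathcal A_j\subset\mathcal B_j\ \text{ where }|V|>\tfrac1{15}.$$

**(iii)** For $x\ne0$, the inequality $|V|\le|z|$ reads $|b-z^2|\le|z||x|$. Hence
$$\mathcal A_j\subset\mathcal C_j\ \text{ where }\tfrac12\le|x|\le\tfrac23,\qquad\mathcal C_j\subset\mathcal A_j\ \text{ where }|x|\ge\tfrac32.$$

On all three sets, $\varrho$ and $\varrho'$ are $O(|s_j|^{1/8})$. Fix $m$ so large that, for all $j\ge m$, they lie in one compact neighborhood of $C$ in $U$. For $n>m$ put
$$\mathcal K_n=(\mathcal A_m\cap\{|x|\le1\})\cup\bigcup_{m\le j<n}\mathcal B_j\cup\bigcup_{m<j<n}\mathcal A_j\cup(\mathcal A_n\cap\{|x|>\tfrac12\})\cup\mathcal C_n,$$
and let $K=\mathcal A_m\cap\{|x|=1\}$. By (i)–(iii), $\mathcal K_n$ is closed, and so it is a compact subset of $D$. The nonempty sets $\mathcal C_n$ converge to $o\notin D$.

On $\mathcal A_j$ we have $x\ne0$, because $x=0$ would give both $b=0$ and $b=z^2\neq0$. Thus, on each level surface of $s_j$, each of $\mathcal A_j,\mathcal B_j,\mathcal C_j$ is given near each of its points by an inequality $|g|\le1$ with $g$ holomorphic. The level set of $g$ through a point of $\mathcal K_n\setminus K$ contains a germ of complex curve in $\mathcal K_n$. By Lemma 2, $D$ is not Stein.

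Finally, $o$ is a singular point. Otherwise $X$ would be a Stein manifold, and $D$ would be Stein by [DG]. ∎

## 8. Connected and relatively compact examples

In both constructions, $K\cup\bigcup_n\mathcal K_n$ is relatively compact in $X$. Choose a Stein open set $X_0\Subset X$ containing its closure. By Lemma 2, $D\cap X_0$ is not Stein, so one of its connected components is not Stein.

The intersection of two Stein open sets is Stein, and so is any union of components of a Stein manifold. This component therefore has all the properties stated for $D$ in Theorem A, respectively Theorem B.
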